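# Finite generation for F-regular rings, and a counterexample to "weak implies strong"

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture, recorded by Datta, Schwede and Tucker, that split-$F$-regular subalgebras of function fields are Noetherian. Consequently, divisorial symbolic Rees algebras of strongly $F$-regular singularities are finitely generated, $\mathbb Q$-factorial globally $F$-regular projective varieties are Mori dream spaces, and excellent $F$-regular rings are strongly $F$-regular. We then construct, in every positive characteristic, a weakly $F$-regular local ring that is not strongly $F$-regular. One of its localizations is a splinter that is not weakly $F$-regular.

## 1. Introduction

All rings have characteristic $p>0$, and $q$ denotes a power of $p$. A domain $R$, not necessarily Noetherian, is *split-$F$-regular* if for every $0\ne c\in R$ some $R$-linear map $R^{1/q}\to R$ sends $c^{1/q}$ to $1$. For $F$-finite Noetherian domains this is *strong $F$-regularity* [HH1]. An excellent ring is called strongly $F$-regular if its local rings satisfy the same condition with the splitting of $1\mapsto c^{1/q}$ replaced by its purity.

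A Noetherian domain is *weakly $F$-regular* if every ideal $I$ is tightly closed: whenever $c\neq0$ and $cz^q\in I^{[q]}$ for all large $q$, one has $z\in I$. It is *$F$-regular* if all its localizations are weakly $F$-regular. It is a *splinter* if it is a direct summand of every finite extension. For excellent rings,

$$\text{strongly }F\text{-regular}\ \Rightarrow\ F\text{-regular}\ \Rightarrow\ \text{weakly }F\text{-regular}\ \Rightarrow\ \text{splinter}.\tag{1}$$

Whether these implications can be reversed has been a central problem since the work of Hochster and Huneke [HH1, HH3].

### Previous results

Datta, Schwede and Tucker [DST] record the conjecture that a split-$F$-regular $k$-subalgebra of a function field over a perfect field $k$ is Noetherian. It was known for valuation rings [DS] and monoid algebras [DST]. They explain that it would give finite generation of divisorial symbolic Rees algebras and of Cox rings. The former was known in dimension at most three for $p>5$, through the minimal model program; see [DST, §1] and [B+].

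Weak $F$-regularity was known to imply strong $F$-regularity in dimension at most three [W], for rings that are $\mathbb Q$-Gorenstein on the punctured spectrum [Mac], and for positively graded algebras over a field [LS]. Aberbach, Huneke and Polstra [AHP] proved it when the anticanonical algebra is Noetherian on the punctured spectrum. The first implication in (1) was reversed in dimension four using the threefold minimal model program [AP]. Tight closure does not commute with localization [BM], but that example left open whether weak $F$-regularity localizes.

Splinters were known to be $F$-regular when they are $\mathbb Q$-Gorenstein [Si] or have finitely generated anticanonical algebra [CEMS]. A normal variety $X$ is *globally $+$-regular* if $\mathcal O_X\to f_*\mathcal O_Y$ splits for every finite surjection $f\colon Y\to X$. Whether projective such varieties are globally $F$-regular, or of Fano type, was also open [B+, O+].

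### New results

**Theorem A.** *Let $A$ be an $F$-finite Noetherian domain. Let $R\supseteq A$ be a split-$F$-regular domain whose fraction field is finitely generated over that of $A$.*

1. *$R$ is Noetherian and $F$-finite. There is a finitely generated $A$-subalgebra $B\subseteq R$ with $R_Q=B_{Q\cap B}$ for every prime $Q$ of $R$.*
2. *If $R$ is contained in a domain finitely generated over $A$, then $R$ is finitely generated over $A$.*

Taking $A=k$ proves the conjecture in [DST].

**Theorem B.** *The following hold in all dimensions and all positive characteristics.*

1. *Let $X$ be a globally $F$-regular integral scheme of finite type over an $F$-finite Noetherian ring $A$. For Weil divisors $D_1,\dots,D_r$, the $A$-algebra $\bigoplus_n H^0(X,\sum n_iD_i)$ is finitely generated. Here $n$ may range over $\mathbb N^r$ or $\mathbb Z^r$.*
2. *On a globally $F$-regular projective variety $X$ over an algebraically closed field, every nef Cartier divisor is semiample. If $X$ is $\mathbb Q$-factorial, it is a Mori dream space.*
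3. *Let $S$ be a strongly $F$-regular domain that is $F$-finite, or excellent and local. The symbolic Rees algebra of every ideal of pure height one is finitely generated over $S$.*
4. *Every excellent $F$-regular ring is strongly $F$-regular.*

By Murthy's localization theorem [HH2, Theorem 8.1], it follows that weakly $F$-regular algebras of finite type over an uncountable field are strongly $F$-regular. For local rings this is false.

**Theorem C.** *Let $k$ be a perfect field of characteristic $p$. There is a four-dimensional local domain $S$, essentially of finite type over $k$, with a prime $\mathfrak p$ of height three, such that:*

1. *$S$ is weakly $F$-regular but not strongly $F$-regular;*
2. *$S_{\mathfrak p}$ is a splinter but is not weakly $F$-regular.*

*Moreover, there is a smooth projective rational surface over $\overline{k(t)}$ that is globally $+$-regular and whose anticanonical divisor is not big. It is neither globally $F$-regular nor of Fano type.*

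Thus the first implication in (1) is an equivalence and the other two are strict. By [W], the dimension of $S$ is the smallest possible.

Theorem A rests on a linear analogue of Poincaré recurrence. A free summand occupying a fixed proportion of $R^{1/q}$ must return to itself in bounded time under any almost invertible operator. This bounds the degrees of generators. Section 5 proves Theorem C and is independent of Sections 2 and 3.

## 2. Recurrence and finite generation

We use freely that $F$-finite Noetherian rings are excellent, and that $F$-finiteness passes to algebras essentially of finite type. We also use the valuative criterion for integral dependence on an ideal of a Noetherian domain. It suffices to test discrete valuations of the fraction field and, for a local domain, those dominating it [HS, Theorem 6.8.3].

Let $A\subseteq R$ be as in Theorem A, and put $K=\operatorname{Frac}R$. We identify $R$-linear maps $R^{1/q}\to R$ with their $K$-linear extensions.

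The ring $R$ is normal. Indeed, if $x\in K$ is integral over $R$, choose $c\neq 0$ with $cx^n\in R$ for all $n\geq0$. A map $\phi$ with $\phi(c^{1/q})=1$ then gives $x=\phi((cx^q)^{1/q})\in R$. Replacing $A$ by a finitely generated $A$-subalgebra of $R$, we may therefore assume:

*Throughout Sections 2 and 3, $A$ is normal with fraction field $K$.*

Put $N_q=[K^{1/q}:K]$.

### 2.1. A positive proportion of free summands

The first lemma is a non-Noetherian version of the positivity of $F$-signature [AL]; compare the proof in [PT].

**Lemma 2.1.** *There are $s>0$, $0\neq c\in A$ and $q_0$ with the following property. For every $q\ge q_0$, the number $a_q=sN_q$ is an integer, and there are $K$-linear maps*

$$K^{\oplus a_q}\xrightarrow{\ \iota_q\ }K^{1/q}\xrightarrow{\ \pi_q\ }K^{\oplus a_q}$$

*satisfying*

$$\pi_q\iota_q=\mathrm{id},\quad \iota_q(A^{\oplus a_q})\subseteq A^{1/q},\quad \pi_q(R^{1/q})\subseteq R^{\oplus a_q},\quad \pi_q(A^{1/q})\subseteq c^{-1}A^{\oplus a_q}.$$

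*Proof.* Choose a $p$-basis $b_1,\dots,b_d$ of $K$ inside $A$. The monomials $b^{I/q}$ with $0\le I_j<q$ form a $K$-basis of $K^{1/q}$.

Fix a nonzero $R$-linear map $\phi\colon R^{1/p}\to R$. Every $K$-linear functional on $K^{1/p}$ has the form $\phi(y\,\cdot)$, so a nonzero $A$-multiple of it maps $R^{1/p}$ into $R$. Apply this to the coordinate functionals, and use the $F$-finiteness of $A$. We obtain $0\ne h\in A$ such that $hB^{1/p}\subseteq B[b^{1/p}]$ for both $B=A$ and $B=R$.

It follows by induction that $h^2B^{1/q}\subseteq B[b^{1/q}]$ for all $q$, because

$$h^2B^{1/(pq)}\subseteq h\,(h^2B^{1/q})^{1/p}\subseteq h\,B^{1/p}[b^{1/(pq)}]\subseteq B[b^{1/(pq)}].$$

Choose $\sigma\colon R^{1/q_0}\to R$ with $\sigma(h^{2/q_0})=1$. For $q=q_0q'$, let $\lambda_I$ be the coordinate functionals on $K^{1/q'}$. Define

$$\iota_q(e_I)=b^{I/q},\qquad \pi_q(f^{1/q})=\Big(\sigma\big((h^2\lambda_I(f^{1/q'}))^{1/q_0}\big)\Big)_I .$$

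The assertions hold with $s=1/N_{q_0}$ and any nonzero $c\in A$ such that $c\,\sigma(A^{1/q_0})\subseteq A$. ∎

Fix these data, and put $m=\lceil 2/s\rceil$.

### 2.2. The recurrence lemma

**Lemma 2.2.** *Let $V$ be a discrete valuation ring with valuation $v$. Let $u$ be an injective endomorphism of a free $V$-module $L$ of rank $N$. Suppose that linear maps $\iota\colon V^{\oplus a}\to L$ and $\pi\colon L\to V^{\oplus a}$, and nonzero elements $\gamma,\theta\in V$, satisfy*

$$\pi\iota=\gamma\cdot\mathrm{id},\qquad \pi u^i\iota\equiv0\pmod\theta\quad(1\le i\le m).$$

*Then*

$$(m+1)\,a\,\big(v(\theta)-v(\gamma)\big)\le N\,v(\theta)+m\,v(\det u).$$

*Proof.* Normalize length so that $\ell(V/x)=v(x)$, and reduce everything modulo $\theta$. Let $W_j\subseteq L/\theta L$ be the sum of the images of $\iota,u\iota,\dots,u^j\iota$.

For $0\le j\le m$, the module $\pi(W_j)$ has length at least $a(v(\theta)-v(\gamma))$. For $1\le j\le m$, we have $uW_{j-1}\subseteq W_j\cap\ker\pi$. The kernel of $u$ on $L/\theta L$ has the same length as its cokernel, and this length is at most $v(\det u)$. Hence

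$$\ell(W_j)\ge \ell(W_{j-1})-v(\det u)+a\big(v(\theta)-v(\gamma)\big).$$

Sum these inequalities, and use $\ell(W_0)\ge a(v(\theta)-v(\gamma))$ and $\ell(W_m)\le Nv(\theta)$. ∎

For $M\subseteq K$, write $v(M)=\inf_{f\in M}v(f)$.

**Proposition 2.3.** *Let $M_0,M_1,\dots$ be $A$-submodules of $K$ containing $A$, with $M_iM_j\subseteq M_{i+j}$. Let $\epsilon\in\{0,1\}$, and assume*

$$\pi_q(M_{nq}^{1/q})\subseteq M_{n+\epsilon}^{\oplus a_q}\qquad(n\ge0,\ q\ge q_0).$$

*Let $v$ be a discrete valuation of $K$ such that $v(M_0)=0$ and $\beta:=\inf_{n\ge1}v(M_n)/n>-\infty$.*

*(a) If $\epsilon=0$, then $v(M_n)=n\beta$ for some $1\le n\le m$.*

*(b) If $\epsilon=1$ and $\beta<0$, then $v(M_{m+1})<0$.*

*Proof.* The $M_n$ increase, $\beta\le0$, and $v(M_n)/n\to\beta$ by subadditivity.

Fix a rational number $\beta'\le\beta$. Adjoining a root of a uniformizer gives a discretely valued extension $(K',v)$ containing an element $\tau$ with $v(\tau)=\beta'$. Let $V$ be its valuation ring. For $q\ge q_0$, put

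$$L=\sum_{n\ge0}V\cdot\big(\tau^{-n}\otimes M_{nq}^{1/q}\big)\ \subseteq\ K'\otimes_KK^{1/q}.$$

The map $\pi=\tau^{-\epsilon}\pi_q$ sends $L$ into $V^{\oplus a_q}$, and $\iota=\iota_q$ sends $V^{\oplus a_q}$ into $L$.

We check that $L$ is free of rank $N_q$. It contains $A^{1/q}$, so it spans the ambient space. It is also stable under multiplication by $A^{1/q}$. If $\pi^1$ is the first coordinate of $\pi$, the functionals $x\mapsto\pi^1(b^{I/q}x)$ form a basis of the dual space, and they take values in $V$ on $L$. Thus $L$ is contained in a finitely generated $V$-module, as required.

Choose $f\in M_q$ with $v(f)=v(M_q)$. Multiplication by $\tau^{-1}\otimes f^{1/q}$ is an endomorphism $u$ of $L$. Since $u^q$ is the scalar $\tau^{-q}f$,

$$v(\det u)=N_q\big(v(M_q)/q-\beta'\big).$$

Moreover, $\pi\iota=\tau^{-\epsilon}\cdot\mathrm{id}$, and the entries of $\pi u^i\iota$ lie in $\tau^{-i-\epsilon}M_{i+\epsilon}$. Set

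$$\delta(\beta')=\min_{1\le i\le m}\big(v(M_{i+\epsilon})-(i+\epsilon)\beta'\big)\ \ge 0.$$

Apply Lemma 2.2 with $v(\theta)=\delta(\beta')$, and divide by $N_q$:

$$(m+1)s\big(\delta(\beta')+\epsilon\beta'\big)\le\delta(\beta')+m\big(v(M_q)/q-\beta'\big).$$

Let $q\to\infty$ and then $\beta'\to\beta$. Writing $\delta=\delta(\beta)$, we obtain

$$(m+1)\,s\,(\delta+\epsilon\beta)\le\delta.\tag{2}$$

Recall that $(m+1)s>2$. If $\epsilon=0$, then (2) forces $\delta=0$, proving (a). If $\epsilon=1$, $\beta<0$ and $v(M_{m+1})\geq 0$, then $\delta=-2\beta$. In that case (2) gives $(m+1)s\le2$, a contradiction. This proves (b). ∎

### 2.3. Proof of Theorem A(2)

For $0\ne\lambda\in cA$, put

$$B_\lambda=R\cap A[1/\lambda].$$

These rings are normal, and $R$ is their directed union.

**Proposition 2.4.** *Each $B_\lambda$ is a finitely generated $A$-algebra.*

*Proof.* The finite $A$-modules $M_n=R\cap\lambda^{-n}A$ have union $B_\lambda$. By Lemma 2.1, they satisfy the hypotheses of Proposition 2.3 with $\epsilon=1$.

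Let $v$ be a discrete valuation of $K$ that is nonnegative on $A[M_{m+1}]$. Then $\beta\ge -v(\lambda)$, and Proposition 2.3(b) gives $\beta=0$. Thus $v$ is nonnegative on $B_\lambda$. Consequently $B_\lambda$ is the normalization of the finitely generated $A$-algebra $A[M_{m+1}]$, and this normalization is finite. ∎

Suppose that $R\subseteq T$, where $T$ is a domain finitely generated over $A$. By generic freeness, $T[1/\lambda]$ is faithfully flat over $A[1/\lambda]$ for some nonzero $\lambda\in cA$. Hence $T[1/\lambda]\cap K=A[1/\lambda]$, so $R=B_\lambda$. This proves Theorem A(2). ∎

## 3. Noetherianity

Call a ring $A\subseteq B\subseteq K$ *stable* if $\pi_q(B^{1/q})\subseteq B^{\oplus a_q}$ for all $q\ge q_0$. The rings $B_\lambda$ are stable, as are localizations of stable rings.

Fix $q\ge q_0$ with $sq>1$, and write $\pi=\pi_q=(\pi^1,\dots,\pi^a)$. To a stable local ring $S$ attach the matrix

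$$\big(\pi^j(xy)\big)_{(j,y),\,x}\qquad(x,y\in S^{1/q},\ 1\le j\le a).$$

Let $\rho(S)$ be its rank modulo the maximal ideal. Equivalently, $\rho(S)$ is the largest size of a minor that is a unit of $S$. The columns depend $K$-linearly on $x$, so $\rho(S)\le N_q$. Any inclusion $S\subseteq S'$ of stable local rings, whether or not it is a local homomorphism, gives $\rho(S)\le\rho(S')$.

The next lemma is a finite-level analogue of the increase of $F$-signature under small birational maps [MPST]. Related valuation estimates for splitting ideals appear in [LP].

**Lemma 3.1.** *Let $(S,\mathfrak n)\subseteq(S',\mathfrak n')$ be a local inclusion of stable local rings essentially of finite type over $A$. If $S$ is normal and $\rho(S)=\rho(S')$, then $S=S'$.*

*Proof.* We may assume $\mathfrak n'\ne0$. Consider the proper ideal

$$J=\{f\in S' : \pi(f^{1/q}S'^{1/q})\subseteq(\mathfrak n')^{\oplus a}\}.$$

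Equality of the ranks implies that, modulo $\mathfrak n'$, the columns indexed by $S^{1/q}$ span all columns of the matrix of $S'$. Thus $S'=S[S'^q]+J$.

The local ring $C=S'/(\mathfrak nS'+J)$ is therefore generated over $\kappa=S/\mathfrak n$ by $p$-th powers. It is essentially of finite type over $\kappa$, and $\Omega_{C/\kappa}=0$. Hence it is a finite separable field extension of $\kappa$. In particular,

$$\mathfrak n'=\mathfrak nS'+J.\tag{3}$$

Let $(V,v)$ be a discrete valuation ring of $K$ dominating $S'$. The module $L=V\cdot S'^{1/q}\subseteq K^{1/q}$ is free of rank $N_q$. For $0\ne f\in J$, the map $\pi$ induces a surjection

$$L/f^{1/q}L\longrightarrow(V/\mathfrak n'V)^{\oplus a}.$$

Comparing lengths gives $N_qv(f)/q\ge a\,v(\mathfrak n')$. Hence $v(J)\ge sq\,v(\mathfrak n')>v(\mathfrak n')$, and (3) yields $v(\mathfrak nS')=v(\mathfrak n')$.

It follows that $\mathfrak n'$ is integral over $\mathfrak nS'$, so $\mathfrak nS'$ is $\mathfrak n'$-primary. The residue field extension is finite. By Zariski's Main Theorem, $S'$ is a localization of a finite birational extension of $S$. Since $S$ is normal and the inclusion is local, $S'=S$. ∎

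**Lemma 3.2.** *Let $B=B_\lambda$, and let $\mathfrak p\subseteq\mathfrak p'$ be primes of $B$. Suppose that $R\subseteq B_{\mathfrak p}$ and $\rho(B_{\mathfrak p'})=\rho(B_{\mathfrak p})$. Then $R_Q=B_{\mathfrak p'}$ for every prime $Q$ of $R$ over $\mathfrak p'$.*

*Proof.* Fix such a $Q$. It suffices to show that $B_\mu\subseteq B_{\mathfrak p'}$ for every nonzero multiple $\mu$ of $\lambda$.

By Proposition 2.4, there is $g\in B\setminus\mathfrak p$ with $B_\mu\subseteq B[1/g]$. Put $M_n=B_\mu\cap g^{-n}B$. Since $B$ and $B_\mu$ are stable, Proposition 2.3(a) applies to every discrete valuation $v$ that is nonnegative on $B$. With $r=m!$, it gives $v(M_r)=r\beta$. Therefore

$$v(M_{rn})=n\,v(M_r)\qquad(n\geq 0).$$

Let $\mathfrak b=g^rM_r\subseteq B$. We have shown that $\mathfrak b^n\subseteq g^{rn}M_{rn}\subseteq\overline{\mathfrak b^n}$. By excellence, $\bigoplus_nM_{rn}$ is finite over the $B$-subalgebra generated by $M_r$. Thus

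$$Y=\operatorname{Proj}\bigoplus_{n\ge0}M_{rn}$$

is proper and birational over $\operatorname{Spec}B$, and the morphism is an isomorphism over $D(g)$.

The scheme $Y$ is covered by the spectra of the rings $\bigcup_nf^{-n}M_{rn}$, for $0\ne f\in M_r$. These rings are stable: before applying any $\pi_{q'}$, write the denominator as a power of $f^{q'}$. The chart for $f=1$ is $\operatorname{Spec}B_\mu$.

By properness, the point of $Y$ over $\mathfrak p$ specializes to a point $y$ over $\mathfrak p'$. Then

$$B_{\mathfrak p'}\subseteq\mathcal O_{Y,y}\subseteq B_{\mathfrak p}.$$

All three rings have the same $\rho$, so $\mathcal O_{Y,y}=B_{\mathfrak p'}$ by Lemma 3.1.

Now $R_Q$ dominates the local rings of $Y$ at both $y$ and $Q\cap B_\mu$. Since $Y$ is separated, these points coincide. Hence $B_\mu\subseteq B_{\mathfrak p'}$. ∎

*Proof of Theorem A(1).* Fix $P\in\operatorname{Spec}R$. Choose $B=B_\lambda$ maximizing $\rho(B_{\mathfrak p})$, where $\mathfrak p=P\cap B$. By Lemma 3.1, passing to any larger $B_\mu$ does not change this local ring. Thus $R\subseteq B_{\mathfrak p}$.

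After clearing denominators, a minor computing $\rho(B_{\mathfrak p})$ uses only elements of $B^{1/q}$. Its value is an element $g\in B\setminus\mathfrak p$. Every $\mathfrak p'\in V(\mathfrak p)\cap D(g)$ then satisfies $\rho(B_{\mathfrak p'})=\rho(B_{\mathfrak p})$. By Lemma 3.2, the equality $R_Q=B_{Q\cap B}$ holds throughout the inverse image of $V(\mathfrak p)\cap D(g)$.

This inverse image is a constructible subset of $\operatorname{Spec}R$ containing $P$. The constructible topology is compact, so finitely many such sets cover $\operatorname{Spec}R$. Taking a common multiple of the corresponding $\lambda$, we find a single $B=B_\lambda$ such that $R_Q=B_{Q\cap B}$ for all $Q$.

Checking locally, every ideal $I\subseteq R$ equals $(I\cap B)R$, and $R^{1/p}=R\cdot B^{1/p}$. Hence $R$ is Noetherian and $F$-finite. ∎

## 4. Proof of Theorem B

Recall that a normal $F$-finite scheme $X$ is *globally $F$-regular* if, for every effective Weil divisor $G$, the map $\mathcal O_X\to\mathcal O_X(G)^{1/q}$ splits for all large $q$ [SS].

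**(1)** Write $D_n=\sum n_iD_i$ and $R=\bigoplus_nH^0(X,D_n)Z^n$. We recall why $R$ is split-$F$-regular; compare [H1].

Let $f=\sum f_nZ^n\in R$, with $f_d\neq0$. Apply global $F$-regularity to $\operatorname{div}(f_d)+D_d$. For large $q$, we obtain a map $\theta\colon\mathcal O_X(D_d)^{1/q}\to\mathcal O_X$ with $\theta(f_d^{1/q})=1$. Checking in codimension one shows that its extension to the function field sends $\mathcal O_X(D_{d+qn})^{1/q}$ into $\mathcal O_X(D_n)$. Consequently,

$$\Big(\sum g_nZ^n\Big)^{1/q}\longmapsto\sum_n\theta(g_{d+qn}^{1/q})Z^n$$

is an $R$-linear map $R^{1/q}\to R$. In the $\mathbb N^r$-graded case, we take $q>\max d_i$. For large $q$, this map sends $f^{1/q}$ to $1$.

If $U$ is a nonempty affine open set disjoint from the supports of the $D_i$, then $R\subseteq\mathcal O(U)[Z_1^{\pm1},\dots,Z_r^{\pm1}]$. Apply Theorem A(2) to the image of $A$ in $R$.

**(2)** Let $D$ be nef and $H$ ample, and choose finitely many homogeneous generators of $\bigoplus_{i,j\ge0}H^0(X,iD+jH)$. Fix $x\in X$. The degrees of the generators not vanishing at $x$ span a closed cone. This cone contains every $(i,j)\in\mathbb N^2$ with $j>0$, because $iD+jH$ is ample. It therefore contains $(1,0)$. Thus some section of a positive multiple of $D$ does not vanish at $x$. Hence $D$ is semiample.

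Also $H^1(X,\mathcal O_X)=0$ by [Sm], so $\operatorname{Pic}X$ is finitely generated and $\operatorname{Pic}(X)_{\mathbb Q}=N^1(X)_{\mathbb Q}$. If $X$ is $\mathbb Q$-factorial, its Cox ring is finitely generated by (1). Thus it is a Mori dream space [HK].

**(3)** The $F$-finite case is (1) for $X=\operatorname{Spec}S$. An excellent strongly $F$-regular local ring has a faithfully flat local extension that is $F$-finite and strongly $F$-regular, by completion and the $\Gamma$-construction [H2, §3]. Symbolic powers of a divisorial ideal are the reflexive hulls of its powers, so they commute with this extension. Finite generation descends by faithful flatness.

**(4)** We use the second main theorem of [AHP].

> **Theorem (Aberbach–Huneke–Polstra).** Let $S$ be an excellent weakly $F$-regular local ring with a canonical module. If its anticanonical algebra is Noetherian on the punctured spectrum, then $S$ is strongly $F$-regular.

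Let $S$ be excellent, local and $F$-regular. By induction on dimension, it is strongly $F$-regular at all nonmaximal primes. So is $\widehat S$, because strong $F$-regularity ascends along regular maps of excellent rings [H2, §3]. Moreover, $\widehat S$ is weakly $F$-regular [HH2]. By (3) and the quoted theorem, $\widehat S$ is strongly $F$-regular. This descends to $S$ by faithful flatness. ∎

## 5. The counterexample

We start afresh with notation. The example is a cone over a family of rational surfaces with parameter $t$. Its special fibre is toric. On its generic fibre, the anticanonical divisor is nef but not big. Nevertheless, sufficiently many plurianticanonical sections lift from the special fibre to very high order in $t$. They produce Frobenius splittings modulo every power of $t$, which suffices for weak $F$-regularity.

The construction was suggested by Ueda's work on neighborhoods of nodal rational curves with non-unitary normal bundle [U], and by the broken lines of [GHK]. The proof uses neither.

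### 5.1. The ring

Let $V=k[t]_{(t)}$, $V_M=V/t^MV$ and $V_\infty=V$. Fix a separable quadratic polynomial $P\in k[\zeta]$ with $P(0)=1$. For example, take $1-\zeta^2$ if $p$ is odd, and $1+\zeta+\zeta^2$ if $p=2$.

Indices $r$ are read modulo $4$. Set

$$(z_0,z_1,z_2,z_3)=(y,x,y^{-1},x^{-1}).$$

For $u=(i,j)\in\mathbb Z^2$, set

$$(u_0,u_1,u_2,u_3)=(j,i,-j,-i),\qquad |u|=\max_r u_r,\qquad \chi^u=x^iy^j=z_r^{u_r}z_{r+1}^{u_{r+1}}.$$

Over $V_M$, define

$$O_r=V_M[z_r^{-1},z_{r+1}^{-1}],\qquad P_r=z_{r+1}^{-2}P(tz_{r+1}),\qquad J_r=(z_r^{-1},P_r)\subseteq O_r.$$

The polynomial $P_r$ is monic of degree two in $z_{r+1}^{-1}$. Hence $J_r^b/J_r^{b+1}$ is free over $V_M$ of rank $2(b+1)$. For integers $a,b\ge0$, put

$$\Gamma_M(a,b)=\bigcap_{r}(z_rz_{r+1})^aJ_r^b\ \subseteq\ V_M[x^{\pm1},y^{\pm1}].$$

Its elements are supported in $|u|\le a$. We have

$$\Gamma_M(a,b)\,\Gamma_M(a',b')\subseteq\Gamma_M(a+a',b+b'),\qquad 1\in\Gamma_M(1,1).\tag{4}$$

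Define

$$R=\bigoplus_{n\ge0}R_nZ^n,\quad R_n=\Gamma_\infty(2n,n),\qquad \mathfrak p=R_+,\quad\mathfrak m=(t)+\mathfrak p,\quad S=R_{\mathfrak m}.$$

**Lemma 5.1.** *We have $\Gamma_M(2n,n)=R_n/t^MR_n$. The domain $R$ is finitely generated over $R_0=V$, and $\dim S=4$.*

*Proof.* The module $\Gamma_M(2n,n)$ is the kernel of the map of finite free modules

$$\bigoplus_{|u|\le2n}V_M\chi^u\longrightarrow\bigoplus_rO_r/J_r^n,\qquad f\longmapsto\big((z_rz_{r+1})^{-2n}f\big)_r .$$

Modulo $t$, we have $J_r=(z_r^{-1},z_{r+1}^{-2})$. The monomials in the source with $2u_r+u_{r+1}>4n$ map to a basis of the $r$-th summand, and the others map to zero there. The former satisfy $u_r>0$ and $u_{r+1}>0$, so the four sets of such monomials are disjoint.

The map is therefore surjective modulo $t$, and hence split surjective over $V$. Its kernel commutes with base change.

It follows that $R/tR$ is the three-dimensional semigroup ring of the cone over the octagon

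$$\{u\in\mathbb R^2: u_r\le2,\ \ 2u_r+u_{r+1}\le4\ \text{ for all }r\}.$$

This ring is finitely generated. Homogeneous lifts of its generators generate $R$, by Nakayama's lemma in each degree. Since $t$ is a nonzerodivisor, $\dim S=4$. ∎

### 5.2. Lifting monomials with small poles

The point of the next lemma is that the pole order grows only like $\sqrt M$.

**Lemma 5.2.** *Let $D\ge1$, $M\ge3D$ and $m\ge11\sqrt{DM}$ be integers. For every $u$ with $|u|\le D$, there is $f_u\in\Gamma_M(m,m)$ such that $f_u\equiv\chi^u\pmod t$.*

*Proof.* We impose the four conditions by successive corrections, as in Schwarz's alternating method. Put $\alpha=2D+\frac12$, and define

$$C_r=\{w\in\mathbb Z^2:|w_{r+1}-\alpha|<w_r\},\qquad h_r(w)=w_{r+1}+w_r^2/\alpha .$$

*Step 1: two inequalities.* Let $w\in C_r$, and write $j=w_r\geq1$ and $i=w_{r+1}$. Since $i>\alpha-j$,

$$h_r(w)>\tfrac34\alpha+(j-\alpha/2)^2/\alpha.\tag{5}$$

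We also claim that

$$h_r(w)-h_{r'}(w)\ge1/\alpha\qquad\text{if }r'\ne r\text{ and }w_{r'}>0.\tag{6}$$

Necessarily $r'=r\pm1$. If $r'=r+1$, then $i\ge1$ and the difference is

$$(i+j)(\alpha+j-i)/\alpha.$$

If $r'=r-1$, then $i\le-1$ and the difference is

$$(j-i)(i+j-\alpha)/\alpha.$$

In each case, the first factor is at least $2$. The second is a positive half-integer, because $w\in C_r$. This proves (6).

*Step 2: correction operators.* Define a $k$-linear operator $T_r$ on $k[t^{\pm1},x^{\pm1},y^{\pm1}]$ as follows. Write a monomial as $t^ez_r^j\zeta^i$, where $\zeta=tz_{r+1}$. If $j\le0$, send it to zero. If $j>0$, replace $\zeta^i$ by the unique $k$-linear combination of

$$\{\zeta^{i'}:|i'-\alpha|<j\}$$

that is congruent to it modulo $P(\zeta)^j$. These $2j$ consecutive powers form a basis of $k[\zeta^{\pm1}]/(P^j)$, so this is well defined.

Every monomial $t^{\ell'}\chi^{w'}$ occurring in $T_r(t^\ell\chi^w)$ satisfies

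$$w'\in C_r,\qquad \ell'-h_r(w')=\ell-h_r(w).\tag{7}$$

*Step 3: the series.* Consider words $\omega=(r_1,\dots,r_e)$ in $\mathbb Z/4$ with distinct adjacent letters, including the empty word. Put

$$F_\omega=(-1)^eT_{r_e}\cdots T_{r_1}\chi^u.$$

Expand these expressions without collecting terms.

For every $r$, we have $h_r(u)\le D+D^2/\alpha<\frac34\alpha$. Suppose $e\ge1$, and put $r=r_e$. By induction using (6) and (7), each monomial $t^\ell\chi^w$ in the expansion of $F_\omega$ has $w\in C_r$ and

$$\ell-h_r(w)>-\tfrac34\alpha+(e-1)/\alpha.$$

Together with (5), this gives

$$\alpha\ell>(w_r-\alpha/2)^2+e-1.$$

In particular, $\ell\ge1$, and $\ell\ge M$ when $e$ is sufficiently large. Thus

$$f_u=\sum_\omega F_\omega\pmod{t^M}$$

is a finite sum in $V_M[x^{\pm1},y^{\pm1}]$, and it is congruent to $\chi^u$ modulo $t$.

On $C_r$ we have $|w|<w_r+\alpha$. Hence every monomial in any of these expansions, including $\chi^u$ itself, satisfies

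$$\ell\ge0,\qquad |w|\le2\alpha+\sqrt{\alpha\ell}.\tag{8}$$

*Step 4: the four conditions.* Fix $r$. Pair each word not ending in $r$ with the word obtained by appending $r$. This writes $f_u$ as a $k$-linear combination, modulo $t^M$, of polynomials

$$G=(1-T_r)(t^\ell\chi^w),$$

all of whose monomials satisfy (8). It suffices to prove that each such $G$ lies in $(z_rz_{r+1})^mJ_r^m$ modulo $t^M$.

We may assume $G\not\equiv0\pmod{t^M}$. Let $\ell_0<M$ and $\ell_1$ be the smallest and largest exponents of $t$ in $G$. The difference between the exponents of $t$ and $z_{r+1}$ is constant in $G$. By (8) and $\alpha\le 3D\le M$,

$$\ell_1\le \ell_0+4\alpha+2\sqrt{\alpha\ell_1}\le5M+2\sqrt{M\ell_1}.$$

Therefore $\ell_1\le16M$. Applying (8) again, every exponent $w'$ in the support of $G$ satisfies

$$|w'|\le6\sqrt{\alpha M}\le 11\sqrt{DM}\le m.$$

With $j=w_r$, we can consequently write

$$(z_rz_{r+1})^{-m}G=z_r^{-(m-j)}G',\qquad j\le m,\quad G'\in k[t,z_{r+1}^{-1}].$$

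If $j\le0$, this lies in $J_r^m$. If $j>0$, the definition of $T_r$ shows that $P_r^j$ divides $G'$ in $k[t^{\pm1},z_{r+1}^{\pm1}]$. Since $P_r$ is prime to both $t$ and $z_{r+1}^{-1}$, the divisibility holds in $k[t,z_{r+1}^{-1}]$. Again the expression lies in $J_r^m$. ∎

### 5.3. Splittings modulo powers of $t$

**Proposition 5.3.** *Let $0\ne c\in R$ and $n\ge1$. For every sufficiently large $q$, there is an additive map $\psi\colon R\to R/t^nR$ such that*

$$\psi(f^qf')=f\,\psi(f')\quad(f,f'\in R),\qquad \psi(c)\notin\mathfrak m/t^nR.$$

*Proof.* Choose a nonzero homogeneous component $c_dZ^d$ of $c$. Write $c_d=t^\ell c'$, where $c'\in V[x^{\pm1},y^{\pm1}]$ is nonzero modulo $t$. A bar will denote reduction modulo $t$. Take $q>\max(d,\ell)$ large, and set

$$M=nq,\qquad D=\lfloor q^{2/3}\rfloor,\qquad m=\lfloor q/4\rfloor.$$

Since $\sqrt{DM}=O(q^{5/6})$, Lemma 5.2 provides lifts $f_u\in\Gamma_M(m,m)$ for all $|u|\le2D$.

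Consider $V_M$-linear combinations of the $f_u$ with $|u|\le D$. Membership in $\Gamma_M(m,m+d)$ imposes

$$\sum_r\operatorname{rank}(J_r^m/J_r^{m+d})=4d(2m+d+1)=O(q)$$

homogeneous linear equations on $(2D+1)^2$ unknowns. For large $q$, there are more unknowns than equations. Lift the coefficient matrix to $V$ and choose a primitive vector in its kernel. This gives

$$g_1\in\Gamma_M(m,m+d)$$

such that $\bar g_1$ is nonzero and supported in $|u|\le D$.

Choose a monomial $\chi^u$ occurring in $\bar g_1\bar c'$. Then $|u|\le D+2d\le2D$. Put $g=g_1f_{-u}$. The Laurent polynomial $\bar g\bar c'$ has nonzero constant term. By (4),

$$g\in\Gamma_M(2m,2m+d)\subseteq\Gamma_M(q-1-2d,\ q-1-d).\tag{9}$$

Define an additive map $\Phi\colon V_{nq}[x^{\pm1},y^{\pm1}]\to V_n[x^{\pm1},y^{\pm1}]$ by setting, for $\lambda\in k$,

$$\Phi(\lambda t^i\chi^w)=\begin{cases}\lambda^{1/q}\,t^{(i-\ell)/q}\,\chi^{w/q}&\text{if }i\equiv\ell\pmod q\text{ and }w\in q\mathbb Z^2,\\0&\text{otherwise.}\end{cases}$$

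This is well defined because $0\le\ell<q$. It satisfies $\Phi(f^qf')=f\Phi(f')$ and

$$\Phi\big((z_rz_{r+1})^{q-1}O_r\big)\subseteq O_r.$$

Since $J_r$ has two generators, $J_r^{qb+q-1}\subseteq(J_r^b)^{[q]}$. It follows that

$$\Phi\big(\Gamma_{nq}(qa+q-1,\ qb+q-1)\big)\subseteq\Gamma_n(a,b).\tag{10}$$

By (4), (9), (10) and Lemma 5.1,

$$\Phi(gR_{d+qi})\subseteq\Gamma_n(2i,i)=R_i/t^nR_i\qquad(i\ge0).$$

We may therefore define

$$\psi\Big(\sum_i a_iZ^i\Big)=\sum_{i\ge0}\Phi(g\,a_{d+qi})Z^i.$$

Because $0\le d<q$, this map has the required semilinearity. The degree-zero component of $\psi(c)$ is $\Phi(t^\ell gc')\in V_n$. Its residue in $k$ is the $q$-th root of the constant term of $\bar g\bar c'$, which is nonzero. ∎

**Corollary 5.4.** *The ring $S$ is weakly $F$-regular.*

*Proof.* Let $I\subseteq S$ be an ideal and $z\in S$. Suppose that $cz^q\in I^{[q]}$ for all large $q$, where $c\neq0$. We may take $c\in R$.

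Fix $n$. For large $q$, localize the map of Proposition 5.3 to obtain $\psi\colon S\to S/t^nS$, with $\psi(c)$ a unit. Applying $\psi$ to $cz^q\in I^{[q]}$ gives $z\in I+t^nS$. This holds for every $n$, so $z\in I$ by Krull's intersection theorem. ∎

### 5.4. The generic fibre and the proof of Theorem C

Put $F=k(t)$. On the boundary component $z_r=\infty$ of $\mathbb P^1_F\times\mathbb P^1_F$, the equation $P(tz_{r+1})=0$ defines two distinct geometric points, neither of them a corner. Let $X$ be the blowup of the resulting eight points. It is a smooth projective rational surface.

Let $H$ be the pullback of the toric boundary, and let $E$ be the total exceptional divisor. By construction,

$$\Gamma_\infty(a,b)\otimes_VF=H^0(X,aH-bE).$$

The strict transform $\Delta=H-E$ of the boundary is anticanonical. It has degree zero on each of its four components. Thus $\Delta$ is nef and $\Delta^2=0$, so $-K_X$ is not big.

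The divisor $L=2H-E=H+\Delta$ has square $24$. It has positive degree on every curve, because $H$ has degree zero only on exceptional curves, where $\Delta$ has positive degree. Hence $L$ is ample.

Thus $R\otimes_VF$ is the section ring of $(X,L)$, and $S_{\mathfrak p}=R_{\mathfrak p}$ is its local ring at the vertex. This local ring has dimension three and is regular on its punctured spectrum.

Suppose that $R_{\mathfrak p}$ were strongly $F$-regular. Then so would be the section ring, and $X$ would be globally $F$-regular [Sm]. But a globally $F$-regular projective variety over an $F$-finite field is of Fano type [SS, Theorem 1.1], and so has big anticanonical divisor. This is a contradiction. Strong $F$-regularity localizes, so $S$ is not strongly $F$-regular. Together with Corollary 5.4, this proves Theorem C(1).

Since $R_{\mathfrak p}$ has an isolated singularity, the theorem of [AHP] quoted in Section 4 shows that it is not weakly $F$-regular. On the other hand, $S$ is a splinter, being excellent and weakly $F$-regular [HH3]. Localizations of splinters are splinters. This proves Theorem C(2).

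Finally, let $f\colon Y\to X$ be a finite surjection, where we may assume that $Y$ is normal and integral. The finite extension

$$R\otimes_VF\ \subseteq\ \bigoplus_{n\geq0}H^0(Y,nf^*L)$$

splits after localization at the vertex. Because the extension is graded, it has a splitting of degree zero. Sheafifying, we see that $\mathcal O_X\to f_*\mathcal O_Y$ splits.

To pass to $\overline F$, it suffices to treat finite covers $Y\to X_{F'}$ with $F'/F$ finite. Choose a nonzero $F$-linear functional on $F'$. Composition with it identifies

$$\operatorname{Hom}_{X_{F'}}(\mathcal O_Y,\mathcal O_{X_{F'}})\cong\operatorname{Hom}_X(\mathcal O_Y,\mathcal O_X),$$

where pushforwards are suppressed. A splitting over $X$ corresponds to a map sending $1$ to a nonzero element of $H^0(X_{F'},\mathcal O)=F'$. Rescaling gives a splitting over $X_{F'}$. Hence $X_{\overline F}$ is globally $+$-regular, although its anticanonical divisor is not big. ∎
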